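\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{enumerate}
\usepackage{url}

\newcommand\R{{\mathbf{R}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\F{{\mathbf{F}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\Ent{{\mathbf{H}}}
\newcommand\MI{{\mathbf{I}}}
\newcommand\rank{\operatorname{rank}}
\newcommand\corank{\operatorname{corank}}
\newcommand\dist{\operatorname{dist}}
\newcommand\eps{\varepsilon}
\newcommand\Bx{{\mathbf x}}
\newcommand\By{{\mathbf y}}
\newcommand\Bz{{\mathbf z}}
\newcommand\Bu{{\mathbf u}}
\newcommand\Bv{{\mathbf v}}
\newcommand\Bw{{\mathbf w}}
\newcommand\Bf{{\mathbf f}}
\newcommand\CF{{\mathcal F}}
\newcommand\CG{{\mathcal G}}
\newcommand\CW{{\mathcal W}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
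\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The rank of Wigner matrices]{Large deviations for the rank of Wigner matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60B20, 60F10, 15B34, 11H06}

\begin{abstract}
We determine, up to a factor $e^{o(N^2)}$, the probability that an $N\times N$ Wigner matrix with bounded integer entries has corank at least $k$. The rate function has a phase transition at $k=N/5$. The method also gives the rate for iid matrices, proves the conjecture of Deneanu and Vu on normal sign matrices, and shows that there are at most $2^{o(N^2)}$ Hadamard matrices of order $N$.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $K\ge1$ and a non-constant random variable $\xi$ with values in $Q=\{-K,\dots,K\}$. Its largest atom is denoted by
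$$\beta=\max_a\P(\xi=a)\in(0,1).$$

Let $X$ be an $N\times N$ matrix whose entries are iid copies of $\xi$. With probability $\beta^{(k+1)N}$ the first $k+1$ rows of $X$ are filled with a given most likely value, and then $X$ has corank at least $k$. For signs, the order of this exponent is correct. This was proved by Rudelson \cite{Ru} for $k=O(\sqrt N)$ and by Hunter, Kwan, Sauermann and Sawhney \cite{HKSS} in general.

\begin{theorem}\label{thm:known}
If $\xi$ is uniform on $\{\pm1\}$, there is a constant $c>0$ such that for large $N$ and $1\le k\le N$,
$$\P(\rank X\le N-k)\le \exp(-ckN).$$
\end{theorem}

For bounded $k$ the optimal constant comes from the work of Tikhomirov \cite{Ti} and of Jain, Sah and Sawhney \cite{JSS}.

Our main concern is the Wigner matrix $A=(a_{ij})$, which is symmetric of size $N$ with $a_{ij}$, $i\le j$, iid copies of $\xi$. Symmetric sign matrices are non-singular with high probability by \cite{CTV}, and with exponentially high probability by \cite{CJMS}. The exact exponential rate of singularity is found in the recent preprint \cite{OA}. Exponential bounds for higher corank, with unspecified constants, are due to Han \cite{Han} and to Liang, Yu and Yu \cite{LYY}. As far as we know, the correct constant has not been identified in either model when the corank is proportional to $N$.

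There are two cheap ways for $A$ to have corank $k$. One can make about $k$ rows constant, which fixes about $kN-k^2/2$ independent entries. One can also make a principal block of size about $(N+k)/2$ constant, which fixes about $(N+k)^2/8$ of them. We prove that nothing is cheaper. Put
$$\eps=(\log N)^{-1/4},\qquad \tau=\eps^{1/3}=(\log N)^{-1/12}.$$

\begin{theorem}[Main result, large deviations of the rank]\label{thm:main}
Uniformly in $1\le k\le N-1$,
$$\P(\rank A\le N-k)=\beta^{\min\left\{kN-\frac{k^2}{2},\ \frac{(N+k)^2}{8}\right\}}\,e^{O(\tau N^2)}.$$
\end{theorem}

Thus for fixed $0<\kappa<1$,
$$\lim_{N\to\infty}\frac{\log\P(\corank A\ge\kappa N)}{N^2\log\beta}=
\begin{cases}\kappa-\kappa^2/2, & \kappa\le 1/5,\\ (1+\kappa)^2/8, & \kappa\ge 1/5.\end{cases}$$
The limit is not differentiable at $1/5$. No such transition occurs without symmetry.

\begin{theorem}\label{thm:iid}
Uniformly in $1\le k\le N-1$,
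$$\P(\rank X\le N-k)=\beta^{kN}e^{O(\eps N^2)}.$$
\end{theorem}

These estimates identify the exponent when $k/N$ is much larger than $\tau$, respectively $\eps$. They say nothing about smaller coranks, and we have not tried to optimize the powers of the logarithm.

Corank $k$ means that $k$ rows are at distance zero from the span of the others, and in $A$ these rows are correlated with that span. For a single distance, Nguyen \cite{Ng} handled this correlation in two moves. Schur complements first turn the problem into one about bilinear forms, in vectors that are independent of a principal minor. The term that remains is then controlled by comparing the matrix with its minor. Our proof uses the first of these moves. If $B$ is a maximal non-singular principal minor and $\Bx_1,\dots,\Bx_k$ are the columns next to it, then all the numbers $\Bx_i^TB^{-1}\Bx_j$ must be entries of $A$. Two difficulties appear at the scale $e^{-cN^2}$.

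\begin{enumerate}
\item The minor $B$ cannot be assumed typical. We need a sharp bound, valid for every $B$, on the probability that all these forms are small.
\item That bound is large only when $B^{-1}$ almost vanishes on a subspace containing many short integer vectors. We need to know how unlikely this is for $B$, and there are far too many subspaces for a union bound.
\end{enumerate}

Both are resolved by the following counting result. Fix a prime $p$ with $N^{1/10}\le p\le2N^{1/10}$ and write $\F$ for the field with $p$ elements. A \emph{box} in $\F^n$ is a translate of the image of $Q^n$.

\begin{theorem}[Containers for subspaces]\label{thm:container}
There is $C=C(K)$ such that for large $N$ and every $n\le3N$ there is a family $\CW_n$ of at most $e^{C\eps N^2}$ subspaces of $\F^n$ with the following properties. To every subspace $V\subset\F^n$ one can assign $W=W(V)\in\CW_n$ so that
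\begin{enumerate}[(i)]
\item $\dim(V+W)\le\dim V+C\eps N$;
\item the intersection of $V+W$ with any box meets at most $e^{C\eps N}$ cosets of $W$.
\end{enumerate}
Moreover,
\begin{enumerate}[(i)]\setcounter{enumi}{2}
\item the dot product has rank at least $\dim W-C\eps N$ on every $W\in\CW_n$.
\end{enumerate}
\end{theorem}

In words, the short vectors of an arbitrary subspace are accounted for by one subspace from a short list. Containers for a single vector modulo $p$ were used for symmetric matrices in \cite{CMMM}. Our proof rests on the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{RS}, on a variant of the canonical filtration of a lattice (see \cite{Gr}), and on the device of reducing mutual information by conditioning on a few samples (see \cite{RT}). The bound needed in (1) is related to work on two sets of vectors with few inner products \cite{KW,RY}, although we do not use those results.

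We end the introduction with three consequences. The first counts graphs by rank. For small $r$ its leading term $rN/2$ agrees with the theorem of Kotlov and Lov\'asz \cite{KL} that a twin-free graph of rank $r$ has $O(2^{r/2})$ vertices.

\begin{corollary}\label{cor:graphs}
For $0\le r\le N$, the number of graphs on $[N]$ whose adjacency matrix has rank at most $r$ is
$$2^{\max\left\{\frac{r^2}{2},\ \frac{rN}{2}-\frac{r^2}{8}\right\}+O(\tau N^2)}.$$
\end{corollary}

Deneanu and Vu \cite{DV} proved that a random sign matrix is normal with probability at most $2^{-(0.302+o(1))N^2}$, and the constant was slightly improved in \cite{FJZ}. They conjectured that the right constant is $1/2$, the one given by symmetric matrices. This is indeed the case.

\begin{corollary}\label{cor:normal}
If $\xi$ is uniform on $\{\pm1\}$, then
$$\P(XX^T=X^TX)=2^{-N^2/2+O(\sqrt\tau N^2)}.$$
\end{corollary}

Finally, the best upper bound known to us for the number of Hadamard matrices is $2^{(1-c)N^2/2}$ with a small $c>0$, due to Ferber, Jain and Zhao \cite{FJZ}. We remove the quadratic term from the exponent.

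\begin{corollary}\label{cor:hadamard}
For every matrix $G$, at most $2^{O(\tau N^2)}$ matrices $X\in\{\pm1\}^{N\times N}$ satisfy $XX^T=G$. In particular this bounds the number of Hadamard matrices of order $N$.
\end{corollary}

As to notation, $N$ is assumed large, logarithms are natural, and implied constants depend only on the law of $\xi$ and on $K$. The letter $C$ is reserved for the constant of Theorem \ref{thm:container}. We add the zero subspace to each $\CW_n$. For a symmetric matrix $M$ and a subspace $W$, we write $\rank(M|_W)$ for the rank of the form $\Bx^TM\By$ on $W$. Since $p>2K$, the largest atom of $\xi$ modulo $p$ is still $\beta$.

\section{Proof of Theorem \ref{thm:main}: main ingredients}\label{sec:main}

For the lower bound, let $a$ be a most likely value of $\xi$. If all entries in the last $k+1$ rows equal $a$, then $\rank A\le N-k$. This has probability $\beta^{kN-k^2/2+O(N)}$. If all entries of a principal block of size $m=\lceil(N+k+1)/2\rceil$ equal $a$, then $\rank A\le1+2(N-m)\le N-k$. This has probability $\beta^{(N+k)^2/8+O(N)}$.

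Reduction modulo $p$ does not increase the rank, so for the upper bound we work over $\F$. Call a symmetric matrix $H$ over $\F$ a \emph{shifted Wigner matrix} if $H=A'+F$, where $F$ is deterministic and symmetric, and $A'$ is symmetric with zero diagonal and iid copies of $\xi$ above the diagonal. After conditioning on the diagonal of $A$, it suffices to prove the following.

\begin{theorem}\label{thm:shifted}
For every shifted Wigner matrix $H$ of size $N$ and $0\le k\le N$,
$$\P(\corank H\ge k)\le\beta^{\min\{kN-k^2/2,\ (N+k)^2/8\}}e^{O(\tau N^2)}.$$
\end{theorem}

The proof is governed by one parameter of a quadratic form.

\begin{definition}
For a symmetric matrix $M$ over $\F$ of size $r\le2N$, let
$$b(M)=\max\{\dim W:\ W\in\CW_r,\ \rank(M|_W)\le\tau N\}.$$
\end{definition}

If $M$ is non-singular then $\rank(M|_W)\ge2\dim W-r$, and so
\begin{equation}\label{eqn:half}
b(M)\le(r+\tau N)/2 .
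\end{equation}

The next statement answers difficulty (1). It is proved in Section \ref{sec:key}.

\begin{theorem}[Key lemma]\label{thm:key}
Let $M$ be a symmetric matrix over $\F$ of size $r\le2N$, and let $k\le N$. Let $\Bx_1,\dots,\Bx_k\in\F^r$ be independent, where $\Bx_j$ is a fixed vector $\Bf_j$ plus a vector of iid copies of $\xi$. Then for any $g_{ij}\in\F$,
$$\P\big(\Bx_i^TM\Bx_j\in g_{ij}+Q\ \text{ for all }i<j\big)\le\beta^{k(r-b(M))}e^{O(\tau N^2)}.$$
\end{theorem}

A symmetric matrix of rank $r$ has a non-singular principal minor of size $r$, indexed by any set of rows that forms a basis of the row space. We separate such a minor from the remaining rows.

\begin{lemma}\label{lemma:schur}
Let $H=A'+F$ be a shifted Wigner matrix of size $m\le N$. Let $I\subset[m]$ have size $r$, put $k=m-r$, and let $B$ be the principal minor of $H$ indexed by $I$. Whenever $B$ is non-singular,
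$$\P(\rank H=r\mid B)\le\beta^{k(r-b(B^{-1}))+k^2/2}\,e^{O(\tau N^2)}.$$
\end{lemma}

\begin{proof}
For $j\notin I$ let $\Bx_j=(H_{ij})_{i\in I}$. We have $\rank H=r$ exactly when the Schur complement of $B$ vanishes, that is, when
\begin{equation}\label{eqn:schur}
H_{ij}=\Bx_i^TB^{-1}\Bx_j\qquad\text{for all }i,j\notin I.
\end{equation}
The minor $B$, the vectors $\Bx_j$, and the entries $H_{ij}$ with $i<j$ outside $I$ are independent. Given $B$ and the $\Bx_j$, the event \eqref{eqn:schur} has probability at most $\beta^{k(k-1)/2}$, and it is impossible unless $\Bx_i^TB^{-1}\Bx_j\in F_{ij}+Q$ for all $i<j$. Now apply Theorem \ref{thm:key} with $M=B^{-1}$.
\end{proof}

We use this lemma twice. The first time we ignore the randomness of $B$.

\begin{corollary}\label{cor:crude}
For a shifted Wigner matrix $H$ of size $m\le N$ and any real $k$,
$$\P(\corank H\ge k)\le\beta^{km/2}e^{O(\tau N^2)}.$$
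\end{corollary}

\begin{proof}
Take a union bound over the at most $2^m$ sets $I$ for which $k'=m-|I|\ge k$. By \eqref{eqn:half}, the exponent in Lemma \ref{lemma:schur} is at least $k'(m-k')/2+k'^2/2-O(\tau N^2)=k'm/2-O(\tau N^2)$.
\end{proof}

This crude bound is enough to settle difficulty (2).

\begin{lemma}\label{lemma:isotropic}
Let $B$ be a shifted Wigner matrix of size $r\le N$. For $0\le b\le r$,
$$\P\big(B\text{ is non-singular and }b(B^{-1})=b\big)\le\beta^{b(r-b)/2}e^{O(\tau N^2)}.$$
\end{lemma}

\begin{proof}
As $|\CW_r|\le e^{O(\eps N^2)}$, we may fix $W\in\CW_r$ of dimension $b$ and bound the probability that $B$ is non-singular with $\rank(B^{-1}|_W)\le\tau N$. On this event, the vectors $\Bw\in W$ with $B^{-1}\Bw\in W^\perp$ form a space of dimension at least $b-\tau N$. For each of them, $\Bu=B^{-1}\Bw$ lies in $W^\perp$ and $B\Bu=\Bw$ is orthogonal to $W^\perp$. Hence the form $B$ has corank at least $b-\tau N$ on $W^\perp$.

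Choose a set $T$ of $r-b$ coordinates onto which $W^\perp$ projects bijectively. Then $W^\perp$ has a basis $(\Bu_i)_{i\in T}$ in which $\Bu_i$ differs from the $i$-th coordinate vector only outside $T$. The number $\Bu_i^TB\Bu_j-B_{ij}$ depends only on entries of $B$ with at least one index outside $T$. Conditionally on those entries, $(\Bu_i^TB\Bu_j)_{i,j\in T}$ is a shifted Wigner matrix of size $r-b$, and Corollary \ref{cor:crude} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shifted}]
Both expressions in the minimum increase with $k\in[0,N]$, so it is enough to bound the probability that the corank equals $k$. Put $r=N-k$. Sum over the set $I$ and over the value $b$ of $b(B^{-1})$. Lemmas \ref{lemma:schur} and \ref{lemma:isotropic} and \eqref{eqn:half} give
$$\P(\rank H=r)\le e^{O(\tau N^2)}\max_{0\le b\le(r+\tau N)/2}\beta^{\psi(b)},\qquad
\psi(b)=k(r-b)+\frac{k^2}{2}+\frac{b(r-b)}{2}.$$
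Since $\psi'=O(N)$, we may restrict $b$ to $[0,r/2]$. The function $\psi$ is concave, so its minimum on this interval is one of
$$\psi(0)=kN-\frac{k^2}{2},\qquad\psi(r/2)=\frac{(r+2k)^2}{8}=\frac{(N+k)^2}{8}.\qedhere$$
\end{proof}

It remains to prove Theorems \ref{thm:key} and \ref{thm:container}.

\section{Proof of Theorem \ref{thm:key}}\label{sec:key}

We will use the following observation of Odlyzko \cite{Od}.

\begin{fact}\label{fact:odlyzko}
If $\Bx\in\F^n$ has independent coordinates whose atoms are at most $\beta$, then $\Bx$ lies in any given coset of a subspace $W$ with probability at most $\beta^{n-\dim W}$.
\end{fact}

Indeed, on such a coset some $\dim W$ coordinates determine all the others.

Let $L=\lceil\tau^{-2}\rceil$, so that $L\eps=O(\tau)$. Split $[k]$ into consecutive intervals $I_1,\dots,I_L$ of length at most $k/L+1$. Put $J_l=I_1\cup\dots\cup I_l$ and $J_0=\emptyset$. Call a tuple $(\Bx_1,\dots,\Bx_k)$ \emph{admissible} if $\Bx_j\in\Bf_j+Q^r$ for all $j$ and $\Bx_i^TM\Bx_j\in g_{ij}+Q$ for all $i<j$. The first two steps are deterministic and concern one admissible tuple.

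\subsection*{Step 1: Set-up}
For $0\le l\le L$ define an injective linear map
$$T_l:\F^r\to\F^r\times\F^{J_l},\qquad T_l\By=\big(\By,(\Bx_i^TM\By)_{i\in J_l}\big),$$
and let $V_l$ be its image. (In the situation of \eqref{eqn:schur}, $V_l$ is the row space of the principal minor indexed by $I\cup J_l$.) The ambient dimension is at most $3N$, so Theorem \ref{thm:container} applies. Set
$$W_l=W(V_l),\qquad Z_l=T_l^{-1}(W_l),\qquad Y_l=Z_0\cap\dots\cap Z_l.$$
All of these depend only on $(\Bx_i)_{i\in J_l}$.

\begin{claim}\label{claim:list}
For $j\in I_{l+1}$, the vector $\Bx_j$ lies in a union of at most $e^{CL\eps N}$ cosets of $Y_l$. This union depends only on $j$ and $(\Bx_i)_{i\in J_l}$.
\end{claim}

\begin{proof}
Let $l'\le l$. By admissibility, $T_{l'}\Bx_j$ belongs to $V_{l'}$ and to the box $(\Bf_j+Q^r)\times\prod_{i\in J_{l'}}(g_{ij}+Q)$. By (ii) this intersection meets at most $e^{C\eps N}$ cosets of $W_{l'}$. The preimage of each of them under $T_{l'}$ is empty or a coset of $Z_{l'}$. Now intersect over $l'=0,\dots,l$.
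\end{proof}

\subsection*{Step 2: Comparison}
We compare level $l$ with level $l+1$. The point is that $W_{l+1}$, which comes from a short list, already carries linear information about the vectors indexed by $I_{l+1}$.

On $W_{l+1}$ consider the linear functionals
$$(\By,\Bz)\mapsto z_i-\Bx_i^TM\By,\qquad i\in J_{l+1}.$$
Their common kernel is $V_{l+1}\cap W_{l+1}$. By (i) it has codimension at most $C\eps N$ in $W_{l+1}$, so it is cut out by at most $C\eps N$ of the functionals. Hence there is a set $I'_{l+1}\subset I_{l+1}$ of size at most $C\eps N$ such that
\begin{equation}\label{eqn:recover}
V_{l+1}\cap W_{l+1}=\big\{(\By,\Bz)\in W_{l+1}:\ z_i=\Bx_i^TM\By\ \text{ for all }i\in J_l\cup I'_{l+1}\big\}.
\end{equation}
Call $l$ \emph{stable} if $\dim Y_l-\dim Y_{l+1}\le\tau N/2$. The spaces $Y_l\subset\F^r$ decrease with $l$, so at most $4/\tau$ values of $l$ are unstable.

\begin{claim}\label{claim:compare}
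Let $l$ be stable and $j\in I_{l+1}$. Then $\Bx_j$ lies in a set $\Sigma_j$ which depends only on $j$, $W_{l+1}$, $I'_{l+1}$ and $(\Bx_i)_{i\in J_l\cup I'_{l+1}}$, and which is a union of at most $e^{C(L+1)\eps N}$ cosets of a subspace of dimension at most $b(M)$.
\end{claim}

\begin{proof}
By \eqref{eqn:recover}, the listed data determine $V_{l+1}\cap W_{l+1}$. They therefore determine its projection $Z_{l+1}$ to $\F^r$, and also $Y_{l+1}$. For every $(\By,\Bz)\in V_{l+1}\cap W_{l+1}$ we have $\Bx_j^TM\By=z_j$. So the data determine the functional $\By\mapsto\Bx_j^TM\By$ on $Y_{l+1}$. Together with Claim \ref{claim:list}, this places $\Bx_j$ in a known union of at most $e^{CL\eps N}$ cosets of
$$U=\{\Bu\in Y_l:\ \Bu^TM\By=0\ \text{ for all }\By\in Y_{l+1}\}.$$

The space $U\cap Y_{l+1}$ is $M$-orthogonal to $U$. By stability it has codimension at most $\tau N/2$ in $U$, and thus $\rank(M|_U)\le\tau N/2$. Let $W=W(U)$. By (i), $W\cap U$ has codimension at most $C\eps N$ in $W$, so
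$$\rank(M|_W)\le\tau N/2+2C\eps N\le\tau N.$$
Hence $\dim W\le b(M)$. Finally, (ii) applied to translates of the box $\Bf_j+Q^r$ shows that the part of this box inside any coset of $U$ meets at most $e^{C\eps N}$ cosets of $W$.
\end{proof}

\subsection*{Putting things together}
The \emph{profile} of an admissible tuple consists of the spaces $W_1,\dots,W_L$, the sets $I'_1,\dots,I'_L$ (chosen by some fixed rule), and the set of stable $l$. There are $e^{O(L\eps N^2)}=e^{O(\tau N^2)}$ profiles. Fix one, and reveal the random vectors in the order
$$I'_1,\ I_1\setminus I'_1,\ I'_2,\ I_2\setminus I'_2,\ \dots$$

Let $l$ be stable, and condition on the vectors indexed by $J_l\cup I'_{l+1}$. If the tuple is to be admissible with our profile, then each $\Bx_j$ with $j\in I_{l+1}\setminus I'_{l+1}$ must fall in the set $\Sigma_j$ of Claim \ref{claim:compare}, which is now fixed. These events are conditionally independent. By Fact \ref{fact:odlyzko} each has probability at most
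$$e^{O(\tau N)}\beta^{r-b(M)}.$$
The number of indices $j$ that are not treated in this way is at most
$$LC\eps N+\frac4\tau\Big(\frac kL+1\Big)=O(\tau N).$$
So the tuple is admissible with the given profile with probability at most $\beta^{k(r-b(M))}e^{O(\tau N^2)}$. Summing over profiles proves Theorem \ref{thm:key}. \qed

\section{Proof of Theorem \ref{thm:container}: preparation}\label{sec:lattice}

In this section we attach to each $V\subset\F^n$ a rational subspace that accounts for its short vectors. In the next one we show that there are few such subspaces.

A subspace $E\subset\R^n$ is \emph{rational} if it is spanned by integer vectors. We then write $\Lambda_E=E\cap\Z^n$, $D(E)=\det\Lambda_E$ (with $D(0)=1$), and $\overline E\subset\F^n$ for the reduction of $\Lambda_E$ modulo $p$. Let $\p i_E$ denote orthogonal projection onto $E^\perp$. The following facts are standard; see \cite{Sch}.

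\begin{fact}\label{fact:lattice}
Let $E$ be rational.
\begin{enumerate}[(a)]
\item We have $\dim\overline E=\dim E$ and $\overline{E^\perp}=\overline E^{\perp}$.
\item We have $D(E)=D(E^\perp)\ge1$, and only finitely many $E$ have $D(E)$ below a given bound.
\item The dual lattice of $\Lambda_{E^\perp}$ is $\pi_E(\Z^n)$.
\item Let $\Gamma$ be a lattice of full rank with $\Lambda_E\subset\Gamma\subset\Z^n$. Every sublattice of $\pi_E(\Gamma)$ of rank $j$ has finite index in $\pi_E(\Gamma\cap E')$ for some rational $E'\supset E$ of dimension $\dim E+j$, and
$$\det\pi_E(\Gamma\cap E')=[\Lambda_{E'}:\Gamma\cap E']\,\frac{D(E')}{D(E)}.$$
\end{enumerate}
\end{fact}

Our one deep input is the reverse Minkowski theorem.

\begin{theorem}[\cite{RS}]\label{thm:RS}
Let $\Lambda$ be a lattice of rank at most $n$, all of whose sublattices have determinant at least $1$. Then for $t\ge10(\log n+2)$,
$$\sum_{\Bv\in\Lambda}e^{-\pi t^2\|\Bv\|_2^2}\le\frac32.$$
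\end{theorem}

From now on
$$t=10(\log(3N)+2),\qquad\alpha=2\log\log N,\qquad\gamma=\alpha/\eps,\qquad\sigma=te^\gamma .$$
Note that $\alpha\le\gamma\le\log p$ and $\log\sigma=O(\gamma)$.

\begin{definition}
A lattice $\Lambda\subset\Z^n$ is \emph{smooth} if $\sum_{\Bv\in\Lambda^*}e^{-\pi\sigma^2\|\Bv\|_2^2}\le3/2$. A rational subspace $E$ is \emph{smooth} if $\Lambda_E$ and $\Lambda_{E^\perp}$ are smooth and $\log D(E)\le\alpha n$.
\end{definition}

\begin{lemma}\label{lemma:structure}
For every subspace $V\subset\F^n$ there is a smooth $E$ such that $\dim(V+\overline E)\le\dim V+\eps n$, and such that the intersection of $V+\overline E$ with any box meets at most $e^{\eps N}$ cosets of $\overline E$.
\end{lemma}

\begin{proof}
Choose a rational subspace $E$ that minimizes
$$\Psi(E)=\log D(E)-\alpha\dim E+\gamma\dim(V+\overline E).$$
It exists by Fact \ref{fact:lattice}(b). The inequality $\Psi(E)\le\Psi(0)$ gives
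$$\log D(E)+\gamma\big(\dim(V+\overline E)-\dim V\big)\le\alpha n.$$
Both terms on the left are non-negative, so $\log D(E)\le\alpha n$ and $\dim(V+\overline E)\le\dim V+\eps n$.

Let $E'\subset E$ be rational of codimension $j$. From $\Psi(E')\ge\Psi(E)$ we get $D(E')/D(E)\ge e^{-\alpha j}$. Apply Fact \ref{fact:lattice}(b)--(d) to $E^\perp$, with $\Gamma=\Z^n$. It follows that every sublattice of $\Lambda_E^*$ of rank $j$ has determinant at least $e^{-\alpha j}\ge e^{-\gamma j}$. Theorem \ref{thm:RS}, applied to $e^\gamma\Lambda_E^*$, shows that $\Lambda_E$ is smooth.

Next let $E'\supset E$ be rational of dimension $\dim E+j$, and put
$$i=\dim(V+\overline{E'})-\dim(V+\overline E)\in[0,j].$$
Now $\Psi(E')\ge\Psi(E)$ reads
\begin{equation}\label{eqn:up}
\log\frac{D(E')}{D(E)}\ge\alpha j-\gamma i.
\end{equation}
The right-hand side is at least $-\gamma j$. As before, this implies that $\Lambda_{E^\perp}$ is smooth. Thus $E$ is smooth.

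Finally, let $\Gamma$ be the lattice of integer vectors whose reduction lies in $V+\overline E$. For $E'$ as above we have $[\Lambda_{E'}:\Gamma\cap E']=p^i$. By Fact \ref{fact:lattice}(d), \eqref{eqn:up} and $\log p\ge\gamma$, every sublattice of $\pi_E(\Gamma)$ of rank $j$ has determinant at least $e^{\alpha j}$. Apply Theorem \ref{thm:RS} to $e^{-\alpha}\pi_E(\Gamma)$. The number of points of $\pi_E(\Gamma)$ of length at most $2K\sqrt n$ is then at most
$$\tfrac32\exp\big(4\pi K^2nt^2e^{-2\alpha}\big)=\exp\big(O(N/\log^2N)\big)\le e^{\eps N}.$$
Two points of $V+\overline E$ in the same box differ by the reduction of some $\Bx\in\Gamma$ with $\|\Bx\|_2\le2K\sqrt n$. The class of this difference modulo $\overline E$ is determined by $\pi_E\Bx$, and the lemma follows.
\end{proof}

\section{Counting smooth subspaces and completing the proof of Theorem \ref{thm:container}}\label{sec:count}

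Put $s=2\sigma$. The \emph{discrete Gaussian} on a lattice $\Lambda$ gives to each $\Bx\in\Lambda$ a probability proportional to $e^{-\pi\|\Bx\|_2^2/s^2}$.

\subsection{Anti-concentration of inner products}

\begin{lemma}\label{lemma:anti}
Let $\Bx$ and $\By$ be independent discrete Gaussians on smooth lattices $\Lambda,\Lambda'\subset\Z^n$. Suppose that the dot product modulo $p$, viewed as a bilinear map on $\Lambda/p\Lambda\times\Lambda'/p\Lambda'$, has rank $j\ge\sqrt N$. Then
$$\P(\Bx\cdot\By=0)\le2/p.$$
\end{lemma}

\begin{proof}
Write $e(\theta)=\exp(2\pi\sqrt{-1}\,\theta)$. The characters of $\Lambda/p\Lambda$ are the maps $\chi(\Bx)=e(\Bx\cdot\Bu)$, where $\Bu\in p^{-1}\Lambda^*$ is taken modulo $\Lambda^*$. Poisson summation gives
$$\varphi(\chi):=\E\chi(\Bx)=\frac{\sum_{\Bv\in\Lambda^*}e^{-\pi s^2\|\Bv+\Bu\|_2^2}}{\sum_{\Bv\in\Lambda^*}e^{-\pi s^2\|\Bv\|_2^2}}\in(0,1].$$
The same identity with $\sigma$ in place of $s$, together with smoothness, shows that $\sum_{\Bv\in\Lambda^*}e^{-\pi\sigma^2\|\Bv+\Bu\|_2^2}\le3/2$. Since $s^2-\sigma^2=3\sigma^2$,
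$$\varphi(\chi)\le\tfrac32\exp\big(-3\pi\sigma^2\dist(\Bu,\Lambda^*)^2\big).$$
Also by smoothness, $\Lambda^*$ has at most $\frac32e^{\pi p^2R^2}$ points of length at most $pR/\sigma$. Hence for every $R>0$,
\begin{equation}\label{eqn:spectrum}
\#\big\{\chi:\ \varphi(\chi)>\tfrac32e^{-3\pi R^2}\big\}\le\tfrac32e^{\pi p^2R^2}.
\end{equation}
The same holds for $\Lambda'$.

Fix $a\in\{1,\dots,p-1\}$. For $\By\in\Lambda'$ let $\chi_\By$ be the character $\Bx\mapsto e(a\,\Bx\cdot\By/p)$ of $\Lambda/p\Lambda$. The homomorphism $\By\mapsto\chi_\By$ has an image of size $p^j$. So the indicator of each fibre is an average of $p^j$ distinct characters of $\Lambda'/p\Lambda'$, multiplied by unimodular constants. Use \eqref{eqn:spectrum} for $\Lambda'$ with $R^2=j/(2\pi p^2)$. For every $\chi$ we obtain
$$\P(\chi_\By=\chi)\le\tfrac32p^{-j}e^{j/2}+\tfrac32e^{-3j/(2p^2)}\le3e^{-j/p^2}.$$
Now use \eqref{eqn:spectrum} for $\Lambda$ with $R^2=\log p$:
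$$\E\,e(a\,\Bx\cdot\By/p)=\E\,\varphi(\chi_\By)\le\tfrac32p^{-3\pi}+\tfrac92\exp\big(\pi p^2\log p-j/p^2\big)\le\frac1p .$$
The last step holds because $p^2\log p=O(N^{1/5}\log N)$ while $j/p^2\ge N^{3/10}/4$. Averaging over all $a$ modulo $p$ shows that $p$ divides $\Bx\cdot\By$ with probability at most $2/p$.
\end{proof}

\subsection{An entropy argument}
For rational subspaces $E,E'$ of the same dimension let
$$d(E,E')=\dim\overline E-\dim(\overline E\cap\overline{E'}).$$
By Fact \ref{fact:lattice}(a), this is the rank of the dot product modulo $p$ between $\Lambda_E$ and $\Lambda_{E'^\perp}$.

\begin{lemma}\label{lemma:packing}
Let $\CF$ be a family of smooth subspaces of $\R^n$ of the same dimension, with $d(E,E')\ge\sqrt N$ for distinct $E,E'\in\CF$. Then $|\CF|\le e^{O(\eps N^2)}$.
\end{lemma}

\begin{proof}
Put $h=3N\log(10s)=O(N\gamma)$ and $m=\lceil4h/\log p\rceil$. Choose $E$ uniformly from the finite family $\CF$. Given $E$, let $\Bx_1,\dots,\Bx_m$ be discrete Gaussians on $\Lambda_E$ and $\By_1,\dots,\By_m$ discrete Gaussians on $\Lambda_{E^\perp}$, all independent. Thus $\Bx_i\cdot\By_j=0$ for all $i,j$.

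We write $\Ent$ for entropy and $\MI$ for mutual information. Each of the $2m$ vectors takes values in $\Z^n$, and by \cite[Lemma 1.3]{Ba} its squared length has mean at most $ns^2/(2\pi)$. Gibbs' inequality, with the weights $e^{-\|\Bx\|_2^2/s^2}$ on $\Z^n$, bounds its entropy by $n/(2\pi)+n\log(1+\sqrt\pi s)\le h$. By the chain rule,
$$\sum_{i,j\le m}\MI(\Bx_i;\By_j\mid\Bx_{<i},\By_{<j})=\MI(\Bx_{\le m};\By_{\le m})\le mh.$$
So we can fix $i,j$ such that $S=(\Bx_{<i},\By_{<j})$ satisfies
\begin{equation}\label{eqn:MI}
\MI(\Bx_i;\By_j\mid S)\le h/m\le\tfrac14\log p,\qquad\Ent(S)\le2mh.
\end{equation}

Let $\mu_z$ be the law of $E$ given $S=z$, and let $q(z)=\max_{E\in\CF}\mu_z(E)$. Given $S=z$, the joint law of $(\Bx_i,\By_j)$ is supported on orthogonal pairs. The product of its marginals is obtained by drawing $E,E'$ independently from $\mu_z$, and then taking independent discrete Gaussians on $\Lambda_E$ and $\Lambda_{E'^\perp}$. Here $E=E'$ with probability at most $q(z)$, and otherwise Lemma \ref{lemma:anti} applies. So the product law gives the orthogonal pairs probability at most $q(z)+2/p$. Therefore
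\begin{equation}\label{eqn:MIlower}
\MI(\Bx_i;\By_j\mid S=z)\ge-\log\big(q(z)+2/p\big).
\end{equation}

By \eqref{eqn:MI}, \eqref{eqn:MIlower} and Markov's inequality, we have $q(S)\ge p^{-1/2}-2/p\ge1/p$ with probability at least $1/2$. By Markov's inequality again, with probability at least $3/4$ the variable $S$ takes a value whose probability is at least $e^{-8mh}$. Let $\CG$ be the set of values with both properties. Then $\P(S\in\CG)\ge1/4$ and $|\CG|\le e^{8mh}$. Since $E$ is uniform, $\P(S=z)\,q(z)\le1/|\CF|$ for every $z$. Summing over $\CG$,
$$\frac1{4p}\le\sum_{z\in\CG}\P(S=z)\,q(z)\le\frac{e^{8mh}}{|\CF|}.$$
It remains to note that
$$mh=O\Big(\frac{N^2\gamma^2}{\log N}\Big)=O\Big(\frac{N^2(\log\log N)^2}{\sqrt{\log N}}\Big)=O(\eps N^2).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:container}]
For each $0\le w\le n$ take a maximal family $\CF_w$ of smooth subspaces of dimension $w$ with pairwise distances at least $\sqrt N$. Let $\CW_n$ consist of the reductions of the members of these families. Lemma \ref{lemma:packing} bounds its size.

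Given $V$, take $E$ from Lemma \ref{lemma:structure}. By maximality there is $E_0\in\CF_{\dim E}$ with $d(E,E_0)<\sqrt N$. Put $W(V)=W=\overline{E_0}$. Then $\dim(V+W)\le\dim(V+\overline E)+\sqrt N$, which gives (i). For (ii), note that $V+W$ meets at most $p^{\sqrt N}$ cosets of $V+\overline E$. Translates of boxes are boxes, so the part of a box inside each of these meets at most $e^{\eps N}$ cosets of $\overline E$. Each coset of $\overline E$ meets at most $p^{\sqrt N}$ cosets of $W$. As $p^{2\sqrt N}\le e^{\eps N}$, we get (ii).

For (iii), the Gram matrix of a basis of $\Lambda_{E_0}$ is an integer matrix with determinant $D(E_0)^2\in[1,e^{2\alpha n}]$. If its corank modulo $p$ is $j$, then $p^j$ divides this determinant. Hence $j\le2\alpha n/\log p\le\eps N$.
\end{proof}

\section{Applications: proofs of Theorem \ref{thm:iid} and the corollaries}

\begin{proof}[Proof of Theorem \ref{thm:iid}]
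The lower bound was noted in the introduction. Suppose that $\rank X\le N-k$. Let $V$ be the row space of $X$ modulo $p$, and put $W=W(V)$, $w=\dim W$ and $g=\dim(V+W)-w$. By (i), $g+w\le N-k+C\eps N$. Some $g$ rows, together with $W$, span $V+W$.

Take a union bound over $W$ and over the set of these rows, and condition on the rows themselves. This fixes $V+W$. By (ii), each of the other $N-g$ rows must lie in one of at most $e^{C\eps N}$ known cosets of $W$. By Fact \ref{fact:odlyzko} this has probability at most $e^{C\eps N^2}\beta^{(N-g)(N-w)}$. Finally,
$$(N-g)(N-w)\ge N(N-g-w)\ge kN-C\eps N^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graphs}]
For the upper bound, apply Theorem \ref{thm:shifted} with $\xi$ uniform on $\{0,1\}$, $F=0$ and $k=N-r$. For the lower bound, count the graphs whose edges lie inside the first $r$ vertices, and those whose edges all meet the first $\lfloor r/2\rfloor$ vertices.
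\end{proof}

In the last two proofs $\xi$ is uniform on $\{\pm1\}$, so $K=1$ and $\beta=1/2$.

\begin{proof}[Proof of Corollary \ref{cor:normal}]
Symmetric matrices give the lower bound. For the upper bound, split $[N]$ into $\lceil\tau^{-1/2}\rceil$ consecutive intervals $I_1,I_2,\dots$ of length $O(\sqrt\tau N)$. Let $m_l$ be the number of indices that come after $I_l$. For $i\in I_l$ put
$$\Bx_i=\big((X_{ia})_a,(X_{ai})_a\big)\in\{\pm1\}^{2m_l},$$
where $a$ runs over those later indices. Let $M_l$ be the diagonal matrix with $m_l$ entries $1$ followed by $m_l$ entries $-1$.

Condition on all entries of $X$ with an index in $I_1\cup\dots\cup I_{l-1}$, and on the block $I_l\times I_l$. The vectors $\Bx_i$, $i\in I_l$, remain independent and uniform. For $i,j\in I_l$, the equation $(XX^T-X^TX)_{ij}=0$ now prescribes the value of $\Bx_i^TM_l\Bx_j$. By Theorem \ref{thm:key} and \eqref{eqn:half}, all these equations hold with conditional probability at most $2^{-|I_l|m_l+O(\tau N^2)}$.

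The equations for $I_l$ are measurable with respect to the conditioning used for $I_{l+1}$, so the bounds multiply. Since $\sum_l|I_l|m_l=N^2/2-O(\sqrt\tau N^2)$ and there are $O(\tau^{-1/2})$ intervals, the corollary follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hadamard}]
We may assume that $G$ has integer entries. Let $M$ be the identity matrix of size $N$. By Theorem \ref{thm:container}(iii), $b(M)\le\tau N+C\eps N$. Theorem \ref{thm:key}, applied to the rows of $X$ with $r=k=N$, gives
$$\P(XX^T=G)\le2^{-N^2+O(\tau N^2)}.\qedhere$$
\end{proof}

\end{document}
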